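\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[The threshold for partial regularity]{\textbf{The sharp threshold for partial regularity\\ of optimal transport maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the exact condition, on the moduli of continuity of the densities and of the Hessian of the cost, under which optimal transport maps are always continuous outside a closed null set. When it holds, the potential is $W^{2,p}_{loc}$ there for every $p<\infty$. It is not enough that the cost be $C^2$, the class for which the partial regularity theorem was originally stated: there are costs arbitrarily $C^2$-close to the quadratic one whose optimal map between uniform densities is discontinuous in every open set. On any closed manifold of dimension at least three, partial regularity holds for $C^{2,\alpha}$ metrics, whereas for a generic $C^2$ metric and generic continuous densities the optimal map is discontinuous in every open set.
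\end{abstract}

\maketitle

\section{Introduction}

For the quadratic cost, optimal maps onto convex domains are regular by the theory of Caffarelli \cite{C90,C92}. For other costs, full regularity is governed by the fourth order condition of Ma, Trudinger, and Wang \cite{MTW}, whose necessity is due to Loeper \cite{L}. Most costs violate this condition, so in general one can only hope for \emph{partial regularity}, that is, regularity outside a closed set of measure zero.

\vskip 10pt

Partial regularity was proved for the quadratic cost by Figalli \cite{F} and Figalli and Kim \cite{FK}. The theorem for general costs is due to De Philippis and Figalli \cite{DF}, who state it for $C^2$ costs and continuous densities. Chen and Figalli \cite{CF} improved the conclusion to $W^{2,p}_{loc}$ for $C^3$ costs. Following the variational approach of Goldman and Otto \cite{GO}, Otto, Prod'homme, and Ried \cite{OPR} gave an independent proof for $C^{2,\alpha}$ costs and H\"older densities. For the quadratic cost and smooth data, the singular set is now known to have dimension at most $n-1$ \cite{CLLLW}. The theory for general costs rests on a perturbation principle: at small scales every cost is $C^2$-close to $-x\cdot y$, and this closeness should be enough to recover Caffarelli's estimates.

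\vskip 10pt

In this paper we show that this principle is false, and we determine what has to replace it. A smooth cost can be arbitrarily $C^2$-close to $-x\cdot y$ and still tear the uniform measure on a disc. For $C^2$ costs the tears can be dense, so the partial regularity theorem fails in that class. The reason is that the affine maps which normalize the sections of the potential preserve the smallness of the oscillation of the densities, but not that of the error in the cost. The densities can make the sections slowly more eccentric, and the eccentricity amplifies the error in the cost. We prove that partial regularity holds for a class of data exactly when the amplified errors are summable over the scales. We also show that the failure is generic on manifolds whose curvature is merely continuous.

\vskip 10pt

Section 2 contains the notation and the statements. In Section 3 we prove the local regularity result, Proposition \ref{p1}. The sharp criterion is established in Section 4, and the Riemannian case is treated in Section 5.

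\section{Preliminaries and main results}

Let $X,Y\subset\R^n$ be bounded open sets, $n\geq2$, carrying positive continuous probability densities $f$ and $g$. We make the usual assumptions on the cost.
\medskip

(\textbf{C0}) $c$ is the restriction to $X\times Y$ of a $C^2$ function on $\R^n\times\R^n$.

(\textbf{C1}) $D_xc(x,\cdot)$ is injective on $Y$ for each $x\in X$.

(\textbf{C2}) $D_yc(\cdot,y)$ is injective on $X$ for each $y\in Y$.

(\textbf{C3}) $D_{xy}c$ is invertible on $X\times Y$.
\medskip

The following facts are standard, see \cite[Chapters 5, 10, 11]{V}. The optimal plan is unique and depends continuously, in the weak topology, on the cost and the marginals. It is induced by a map $T$, whose a.e.\ inverse $T^*$ is optimal from $g$ to $f$. There are semiconvex potentials $u,v$ such that
$$
\Phi(x,y):=u(x)+v(y)+c(x,y)\geq0,\qquad \Phi(x,T(x))=0\quad\text{a.e.},
$$
and conversely a plan concentrated on the zero set of such a function is optimal. In particular
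\begin{equation}\label{eq:T}
\nabla u(x)=-D_xc(x,T(x))\qquad\text{a.e.}
\end{equation}
At almost every $x$ the function $u$ is twice differentiable, meaning that it has a second order expansion and $\nabla u$ has the corresponding first order expansion. Moreover, with $y=T(x)$,
\begin{equation}\label{eq:MA}
H(x):=D^2u(x)+D_{xx}c(x,y)\geq0,\qquad \det H(x)=|\det D_{xy}c(x,y)|\,\frac{f(x)}{g(y)}.
\end{equation}
The symmetric statements hold for $v$. We call $(x_0,y_0)\in X\times Y$ a \emph{good pair} if $\Phi(x_0,y_0)=0$, the potentials are twice differentiable at $x_0$ and $y_0$, and \eqref{eq:MA} and its analogue for $v$ hold there. Thus $(x,T(x))$ is a good pair for a.e.\ $x$. We say that $T$ is continuous on an open set if it agrees a.e.\ on that set with a continuous map.

A \emph{modulus} is a continuous concave nondecreasing function on $[0,\infty)$ vanishing at $0$. We write $f\in C^{0,\varpi}$ if $f$ has modulus of continuity $C\varpi$ for some $C$, and $c\in C^{2,\omega}$ if $D^2c\in C^{0,\omega}$. Set
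$$
\omega_j:=\omega(2^{-j}),\qquad \varpi_j:=\varpi(2^{-j}),\qquad S_j:=\varpi_0+\dots+\varpi_j.
$$
Our condition is
\begin{equation}\label{crit}
\sum_{j\geq0}\omega_j\,e^{KS_j}<\infty\qquad\text{for every }K>0.
\end{equation}

\begin{theorem}\label{t1}
Let $c\in C^{2,\omega}_{loc}$ satisfy $(\mathbf{C0})$--$(\mathbf{C3})$, let $f,g\in C^{0,\varpi}_{loc}$ be positive, and assume \eqref{crit}. Then there are relatively closed null sets $\Sigma_X\subset X$ and $\Sigma_Y\subset Y$ such that $T:X\setminus\Sigma_X\to Y\setminus\Sigma_Y$ is a homeomorphism, and
$$
u\in W^{2,p}_{loc}(X\setminus\Sigma_X),\qquad v\in W^{2,p}_{loc}(Y\setminus\Sigma_Y)\qquad\text{for every }p<\infty.
$$
\end{theorem}

Condition \eqref{crit} is also necessary, even if one only asks for continuity.

\begin{theorem}\label{t2}
Let $\Omega\subset\R^2$ be a bounded convex open set of area one, let $X=Y=\Omega\times(0,1)^{n-2}$, and let $\delta>0$. There exist costs satisfying $(\mathbf{C0})$--$(\mathbf{C3})$ with each of the following properties.
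\begin{enumerate}
\item[(i)] $c\in C^\infty$, $\|c+x\cdot y\|_{C^2}\leq\delta$, and the optimal map for $f=g=1$ is not continuous.
\item[(ii)] If $\sum_j\omega_j=\infty$: $\|c+x\cdot y\|_{C^{2,\omega}}\leq\delta$, and the optimal map for $f=g=1$ is not continuous on any nonempty open set.
\item[(iii)] If \eqref{crit} fails: $c\in C^{2,\omega}$ and, for $g=1$ and some $f\in C^{0,\varpi}$ with $\frac12\leq f\leq2$, the optimal map is not continuous on any open set of full measure.
\end{enumerate}
\end{theorem}

\begin{remark}\label{r1}
For Dini densities, and in particular for smooth or constant ones, $S_j$ is bounded. The exact condition is then that $D^2c$ be \emph{Dini} continuous.

For arbitrary continuous densities, the exact condition is that $D^2c$ be \emph{H\"older} continuous. Indeed $S_j=o(j)$, so \eqref{crit} holds if $\omega(r)=r^\alpha$. If $\omega$ is not bounded by a multiple of any power, there are $j_m\to\infty$ with $\omega_{j_m}\geq e^{-j_m/m}$, and \eqref{crit} fails for any modulus with $\varpi_{j_m}\geq1/m$.
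\end{remark}

\begin{remark}
By Theorem \ref{t2}(ii), the partial regularity theorem of \cite{DF} does not hold for all $C^2$ costs. By (i) with $X$ a disc, the smallness thresholds in \cite[Theorem 2.3 and Proposition 2.4]{CF} cannot be independent of the higher norms of the cost, as is stated there. Theorem \ref{t1} confirms partial regularity for $C^{2,\alpha}$ costs, and contains \cite[Theorem 2.1]{CF}. Its proof uses no regularity result from these papers.
\end{remark}

Now let $M$ be a closed connected smooth manifold with a fixed smooth volume measure. Let $\mathcal X$ be the set of triples $(\G,f,g)$, where $\G$ is a $C^2$ Riemannian metric and $f,g$ are positive continuous probability densities. With the $C^2\times C^0\times C^0$ topology, $\mathcal X$ is a Baire space. Each triple has a unique optimal map for the cost $d_\G^2/2$ \cite{Mc}.

\begin{theorem}\label{t3}
\begin{enumerate}
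\item[(i)] If $(\G,f,g)\in\mathcal X$ and $\G\in C^{2,\alpha}$ for some $\alpha>0$, then the conclusion of Theorem \ref{t1} holds.
\item[(ii)] Let $n=\dim M\geq3$. For each nonempty open set $B\subset M$, the triples whose optimal map is continuous on $B$ form a nowhere dense subset of $\mathcal X$. Hence, for a residual set of triples, the optimal map is not continuous on any nonempty open set.
\end{enumerate}
\end{theorem}

In particular, smooth triples with a discontinuous optimal map are dense in $\mathcal X$. So no pinching of the curvature and of the densities, however tight, implies continuity, even near the round sphere or a flat torus. Our proof of (ii) does not cover surfaces.

The positive statements follow from the next proposition.

\begin{proposition}\label{p1}
Under the assumptions of Theorem \ref{t1}, let $(x_0,y_0)$ be a good pair. Then $x_0$ has a neighborhood in which $u\in W^{2,p}_{loc}$ for every $p<\infty$.
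\end{proposition}

\section{Proof of Proposition \ref{p1}}

We iterate affine renormalizations, as in \cite{C90,DF}. As in \cite{GO,OPR}, the model solution is harmonic, although here the approximation comes from the maximum principle. In this section $C,C_1,C_2$ are dimensional constants, and we work in a fixed compact neighborhood of $(x_0,y_0)$.

\subsection{Flat frames}
A \emph{frame} $\F=(\bar x,\bar y,P,Q,r)$ consists of two points, two matrices, and a radius, such that
\begin{equation}\label{norm}
-P^TD_{xy}c(\bar x,\bar y)Q=\Id,\qquad f(\bar x)|\det P|=g(\bar y)|\det Q|.
\end{equation}
In the coordinates $(\bar x+rPx,\bar y+rQy)$, we denote by $\tilde T,\tilde\Phi,\tilde f,\tilde g,\tilde c$ the expressions of
$$
T,\quad \frac{\Phi}{r^2},\quad \frac f{f(\bar x)},\quad \frac g{g(\bar y)},\quad
\frac{c-c(\cdot,\bar y)-c(\bar x,\cdot)+c(\bar x,\bar y)}{r^2}.
$$
Then $\tilde T_\sharp\tilde f=\tilde g$ and $\tilde\Phi=\tilde u+\tilde v+\tilde c$, where $\tilde u:=\tilde\Phi(\cdot,0)$ and $\tilde v:=\tilde\Phi(0,\cdot)-\tilde\Phi(0,0)$. The matrix $H$ in \eqref{eq:MA} becomes $P^THP$. Define
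$$
\delta(\F):=\|\tilde c+x\cdot y\|_{C^2(B_1\times B_1)}+\|\tilde f-1\|_{L^\infty(B_1)}+\|\tilde g-1\|_{L^\infty(B_1)}.
$$
With $\Lambda:=\max\{\|P\|,\|Q\|\}$ and a constant $C_*$ depending on the data,
\begin{equation}\label{defect}
\delta(\F)\leq C_*\bigl(\Lambda^2\omega(\Lambda r)+\varpi(\Lambda r)\bigr).
\end{equation}
The factor $\Lambda^2$ is the amplification mentioned in the introduction.

Let $\kappa\in(0,1)$ be a dimensional constant, to be fixed in Lemma \ref{step}. We say that $\F$ is \emph{$\e$-flat} if:
\begin{enumerate}
\item[(F1)] $\bigl|\tilde\Phi(x,y)-\frac12|x-y|^2\bigr|\leq\e$ in $B_1\times B_1$;
\item[(F2)] for a.e.\ $x$, if one of $x,\tilde T(x)$ lies in $B_{3/4}$, then both lie in $B_1$;
\item[(F3)] $\delta(\F)\leq\kappa\e$.
\end{enumerate}
By (F1), the pairs in (F2) satisfy
\begin{equation}\label{disp}
|x-\tilde T(x)|\leq\sqrt{2\e}.
\end{equation}

\begin{lemma}\label{start}
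There are $P,Q$ such that, for every $\e>0$, the frame $(x_0,y_0,P,Q,r)$ is $\e$-flat when $r$ is small.
\end{lemma}

\begin{proof}
Take $P=H(x_0)^{-1/2}$ and define $Q$ by the first identity in \eqref{norm}. The second identity is then \eqref{eq:MA}. As $r\to0$, $\tilde\Phi$ converges uniformly to a nonnegative form $\frac12|x|^2-x\cdot y+\frac12Ay\cdot y$. Nonnegativity gives $A\geq\Id$, and the equation for $v$ gives $\det A=1$. So $A=\Id$, which proves (F1). By \eqref{eq:T}, (\textbf{C1})--(\textbf{C3}), and the implicit function theorem, $\tilde T$ and its inverse converge to the identity in $L^\infty(B_1)$. This gives (F2), and (F3) follows from \eqref{defect}.
\end{proof}

\subsection{Improvement of flatness}
Fix $\eta\in C_c^\infty(B_{3/4})$ with $0\leq\eta\leq1$ and $\eta=1$ on $B_{5/8}$.

\begin{lemma}[Harmonic approximation]\label{harm}
Let $\F$ be $\e$-flat with $\e$ small, and set $\delta=\delta(\F)$. There is a harmonic function $h$ in $B_{1/2}$, with $|h|\leq\e$, such that
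$$
\Bigl|\tilde\Phi(x,y)-\tfrac12|x-y|^2-h(x)+h(y)\Bigr|\leq C(\delta+\e^{3/2})\qquad\text{in }B_{1/2}\times B_{1/2}.
$$
\end{lemma}

\begin{proof}
Set $\varphi:=\tilde u-\frac12|x|^2$, $\psi:=\tilde v-\frac12|y|^2$, and $\sigma:=\delta+\e^{3/2}$. Then $|\varphi|\leq\e$, $|\psi|\leq2\e$, and
\begin{equation}\label{split}
\Bigl|\tilde\Phi(x,y)-\tfrac12|x-y|^2-\varphi(x)-\psi(y)\Bigr|\leq\delta.
\end{equation}
By \eqref{eq:MA}, (F2), and the arithmetic-geometric mean inequality, $\Delta\tilde u\geq n-C\delta$ a.e.\ in $B_{3/4}$. The singular part of $D^2\tilde u$ is nonnegative, and the same applies to $\tilde v$. Hence, in the sense of distributions,
$$
\Delta\varphi\geq-C\delta,\qquad\Delta\psi\geq-C\delta\qquad\text{in }B_{3/4}.
$$
Since $\tilde\Phi(x,x)\geq0$, \eqref{split} gives $\varphi+\psi\geq-\delta$. Since $\tilde\Phi(x,\tilde T(x))=0$, it also gives $\varphi+\psi\circ\tilde T\leq\delta$ on the pairs in (F2). Thus, by \eqref{disp},
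$$
\int\eta\varphi\tilde f+\int\eta\psi\tilde g
=\int\Bigl[\eta\,(\varphi+\psi\circ\tilde T)+(\eta\circ\tilde T-\eta)\,\psi\circ\tilde T\Bigr]\tilde f\leq C\sigma .
$$
So the nonnegative function $\varphi+\psi+\delta$ has integral at most $C\sigma$ on $B_{5/8}$. The mean value inequality yields $|\varphi+\psi|\leq C\sigma$ in $\overline B_{1/2}$.

Let $h$ be harmonic in $B_{1/2}$ and equal to $\varphi$ on the boundary. The maximum principle gives $\varphi\leq h+C\sigma$ and $\psi\leq-h+C\sigma$. The opposite bounds follow from $\varphi+\psi\geq-\delta$, and we conclude by \eqref{split}.
\end{proof}

\begin{lemma}\label{step}
There are dimensional constants $\theta,\kappa,\bar\e>0$ with the following property. Let $\F$ be $\e$-flat, $\e\leq\bar\e$, and let $z\in B_{1/8}$. Then there is a frame $\F'=(\bar x+rPz,\bar y',P',Q',\theta r)$ which satisfies {\rm(F1)} with $\e/2$ in place of $\e$, satisfies {\rm(F2)}, and obeys
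$$
\|P^{-1}P'-\Id\|+\|Q^{-1}Q'-\Id\|\leq C_1\e.
$$
In the coordinates of $\F$, the two unit balls of $\F'$ are contained in $B_{1/4}$.
\end{lemma}

\begin{proof}
Let $b=\nabla h(z)$ and $A=D^2h(z)$, so that $|b|+\|A\|\leq C\e$ and $\tr A=0$. Put
$$
x=z+\theta e^{-A/2}x',\qquad y=z+b+\theta e^{A/2}y'.
$$
Then $\theta(x'-y')=x-y+b+\frac12A(x+y-2z)+O(\e^2)$. If $\e\ll\theta\ll1$ and $x',y'\in B_2$, Taylor's formula for $h$ gives
$$
\tfrac{\theta^2}2|x'-y'|^2=\tfrac12|x-y|^2+h(x)-h(y)+O(\e\theta^3+\e^2).
$$
Since $\det e^{A}=1$, the matrices $Pe^{-A/2}$ and $Qe^{A/2}$ satisfy \eqref{norm} at the new center up to relative errors $O(\delta)$. We restore \eqref{norm} by multiplying them on the right by matrices $\Id+O(\delta)$. By Lemma \ref{harm}, the resulting frame satisfies (F1) with constant
$$
C\e\bigl(\theta+\theta^{-2}(\kappa+\sqrt\e)\bigr).
$$
This is at most $\e/2$ if we choose first $\theta$, and then $\kappa$ and $\bar\e$, small. Finally, \eqref{disp} becomes $|x'-y'|\leq C\sqrt\e/\theta<1/4$, which gives (F2).
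\end{proof}

We call \emph{descendants of generation $k$} the frames obtained by applying Lemma \ref{step} $k$ times, with arbitrary choices of $z$. We may assume $\theta e^{C_1\bar\e}\leq1/2$. Condition \eqref{crit} enters only in the next lemma.

\begin{lemma}\label{iter}
There are arbitrarily small $r>0$ and numbers $\e_k\leq\bar\e$, $\e_k\to0$, such that all descendants of generation $k$ of the frame in Lemma \ref{start} are $\e_k$-flat.
\end{lemma}

\begin{proof}
Let $\Lambda_0=\max\{\|P\|,\|Q\|\}$ and $r=2^{-\ell}/\Lambda_0$, with $\ell$ so large that the frame is $\bar\e$-flat. Set $\e_0=\bar\e$ and
$$
\Lambda_{k}=\Lambda_{k-1}e^{C_1\e_{k-1}},\qquad
\e_{k}=\tfrac12\e_{k-1}+\tfrac{C_*}{\kappa}\bigl(\Lambda_{k}^2\omega_{\ell+k}+\varpi_{\ell+k}\bigr).
$$
Let $E_k:=\sum_{j=1}^k\Lambda_j^2\omega_{\ell+j}$. Summing the recursion gives
$$
\sum_{j\leq k}\e_j\leq2\bar\e+\tfrac{2C_*}{\kappa}(E_k+S_{\ell+k}).
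$$
So if $E_k\leq1$, then $\Lambda_{j}^2\leq C'e^{KS_{\ell+j}}$ for all $j\leq k+1$, with $C'$ and $K$ independent of $k$ and $\ell$. Therefore
$$
E_{k+1}\leq C'\sum_{i>\ell}\omega_ie^{KS_i}.
$$
By \eqref{crit} and induction, $\sup_kE_k\to0$ as $\ell\to\infty$. For large $\ell$ it follows that $\e_k\leq\bar\e$ and $\e_k\to0$. A descendant of generation $k$ has $\Lambda\leq\Lambda_k$ and $\Lambda\theta^kr\leq2^{-\ell-k}$. Its flatness now follows by induction from Lemma \ref{step} and \eqref{defect}.
\end{proof}

By \eqref{norm}, $(\det P)^2=g/(f|\det D_{xy}c|)$ at the center of a frame. We take $r$ so small that $|\det P|$ varies by at most a factor $2$ among the descendants.

\subsection{$W^{2,p}$ estimate}
We use a stopping time argument in the spirit of \cite{C90,DFS,CF}. It is applied directly to the Hessian measure, so no regularization is needed.

For an $\e$-flat frame $\F$, consider on $B_{3/4}$ the nonnegative measures
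$$
\mathcal H:=D^2\tilde u+D_{xx}\tilde c(x,\tilde T(x))\,dx,\qquad \mu:=\tr\mathcal H,\qquad \mu_0:=\mu-(n-C\delta(\F))\,dx.
$$
Integrating by parts and using (F1) and (F3), we get
\begin{equation}\label{avg}
\Bigl\|\int\eta\,d\mathcal H-\Id\int\eta\Bigr\|\leq C\e,\qquad\text{hence}\qquad \mu_0(B_{1/2})\leq C\e.
\end{equation}
Let $d(z):=\limsup_{\varrho\to0}\mu(B_\varrho(z))/|B_\varrho|$, and define
$$
m_k(\lambda):=\sup\mu\bigl(B_{1/8}\cap\{d>\lambda\}\bigr)\leq C,
$$
where the supremum is taken over all descendants of generation at least $k$.

\begin{lemma}\label{decay}
$m_k(C_2\lambda)\leq C\bigl(\sup_{j\geq k}\e_j\bigr)m_k(\lambda)$ for all $\lambda\geq1$.
\end{lemma}

\begin{proof}
Fix such a descendant $\F$, which is $\e$-flat with $\e=\sup_{j\geq k}\e_j$, and work in its coordinates. For $z\in B_{1/8}$, consider its successive descendants centered at $z$. Their unit balls in the source are ellipsoids $z+\theta^iR_iB_1\subset B_{1/4}$, with $\frac12\leq|\det R_i|\leq2$. Stop at the first $i=i(z)$ with $\|R_i^{-1}\|^2\geq4n$. Up to and including this index, $\|R_i\|+\|R_i^{-1}\|\leq C$.

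If we never stop, \eqref{avg} in each of these frames gives $\mu(z+\theta^iR_iB_{1/2})\leq C\theta^{in}$ for all $i$. Hence $d(z)\leq C_2$.

If we stop at $i$, then by \eqref{avg} in the stopping frame a weighted average of $\mathcal H$ over $z+\theta^iR_iB_1$ is at least $\frac12R_i^{-T}R_i^{-1}$. The trace of this matrix is at least $2n$, so
$$
\mu_0(z+\theta^iR_iB_1)\geq\theta^{in}/C.
$$
Let $\varrho_z:=\theta^i/C$, with $C$ so large that $B_{5\varrho_z}(z)\subset z+\theta^iR_iB_{1/8}$. On $B_{\varrho_z}(z)$ the maximal function of $\mu_0|_{B_{1/2}}$ is bounded below by a dimensional constant. By Vitali's lemma, choose disjoint balls $B_{\varrho_z}(z)$ whose fivefold dilates cover all the stopped points. The weak $(1,1)$ inequality and \eqref{avg} give $\sum\varrho_z^n\leq C\e$.

On each $B_{5\varrho_z}(z)$, the measure $\mu$ and the function $d$ are comparable, after rescaling, to those of the stopping frame. So, for $C_2$ large,
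$$
\mu\bigl(B_{5\varrho_z}(z)\cap\{d>C_2\lambda\}\bigr)\leq C\varrho_z^n\,m_k(\lambda).
$$
Summing over the balls proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Given $p$, Lemmas \ref{iter} and \ref{decay} provide $k$ such that $m_k(\lambda)\leq C_p\lambda^{-p}$ for $\lambda\geq1$. The singular part of $\mu$ is concentrated on $\{d=\infty\}$. Thus, in every frame of generation $k$, $\mu$ is absolutely continuous on $B_{1/8}$ with density in $L^p$. Since $\mathcal H\geq0$, we get $\tilde u\in W^{2,p}(B_{1/8})$. Every point of $x_0+rPB_{1/8}$ is the center of a frame of generation $k$, and this neighborhood does not depend on $p$.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

\subsection{Proof of Theorem \ref{t1}}
Let $(x_0,y_0)$ be a good pair. We apply Proposition \ref{p1} to $u$ and, by symmetry, to $v$. Both are then $C^1$ near $x_0$ and $y_0$. By \eqref{eq:T} and its analogue for $v$, the maps $T$ and $T^*$ are continuous there. Being inverse to each other, they define a homeomorphism between neighborhoods of $x_0$ and $y_0$. The unions of these neighborhoods over all good pairs are open sets of full measure with the required properties. \qed

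\subsection{A family of explicit solutions}
It suffices to prove Theorem \ref{t2} for $n=2$: in the other variables one takes the cost $-x''\cdot y''$ and the identity map. We use the classical fact that a partial Legendre transform linearizes the planar Monge-Amp\`ere equation.

Write $z=(s,t)$ and $W_0:=\frac12(s^2-t^2)$. Let $U,V$ be smooth and equal to $W_0$ outside a compact subset of $\Omega$, with $U_{tt}\leq0\leq V_{ss}$. Set
$$
c(x,y):=-x\cdot y-(U-V)(x_1,y_2),\qquad \mathbf x(z):=(s,-U_t),\qquad \mathbf y(z):=(V_s,t).
$$
Any cost $-x\cdot y-\beta(x_1,y_2)$ with $\beta\in C^2$ satisfies (\textbf{C0})--(\textbf{C3}), because
$$
-D_xc=(y_1+\beta_s(x_1,y_2),\,y_2),\qquad -D_yc=(x_1,\,x_2+\beta_t(x_1,y_2)).
$$
The maps $\mathbf x$ and $\mathbf y$ are monotone along vertical and horizontal lines respectively, and send $\Omega$ onto itself. Hence, if
\begin{equation}\label{jac}
V_{ss}=-U_{tt}\;f\circ\mathbf x,
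\end{equation}
the plan $\gamma:=(\mathbf x,\mathbf y)_\sharp(V_{ss}\mathbf 1_\Omega\,dz)$ has marginals $f$ and $1$. It is optimal. Indeed, the functions
$$
u(x):=\sup_t\{x_2t+U(x_1,t)\},\qquad v(y):=\sup_s\{sy_1-V(s,y_2)\}
$$
satisfy $u+v+c\geq0$, as one sees by taking $t=y_2$ and $s=x_1$. By concavity, equality holds at each point $(\mathbf x(z),\mathbf y(z))$.

Suppose that $U_{tt}=0$ on an open square $I\times(t_-,t_+)$, and let $\xi(s)$ be the value of $-U_t$ there. Then $\gamma$ gives no mass to the open sets
\begin{equation}\label{tear}
\{x_1\in I,\ x_2>\xi(x_1),\ y_2<t_+\},\qquad \{x_1\in I,\ x_2<\xi(x_1),\ y_2>t_-\}.
\end{equation}
So the optimal map jumps across the graph of $\xi$, which we call a \emph{tear}. A tear survives any modification of $U,V$ away from the square. Since the sets \eqref{tear} are open, it also survives in weak limits of the corresponding plans.

We shall use an elementary consequence of concavity. If $|F_j|\leq\omega(d_j)$ and $\mathrm{Lip}\,F_j\leq\omega(d_j)/d_j$, then $F_j$ has modulus of continuity $2\omega$. If moreover the supports have bounded overlap, then $\sum F_j$ has modulus $C\omega$.

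The next lemma creates a tear. It adapts the classical counterexample to $C^2$ estimates for the Poisson equation with continuous right hand side. Let $r_j:=2^{-j}$.

\begin{lemma}\label{block}
Suppose that $-U_{tt}=V_{ss}=\rho_0>0$ is constant on $B_{r_i}(z_0)\Subset\Omega$, and that $\e\sum_{j\geq i}\omega_j>\rho_0$. Then $U,V$ can be modified inside this ball so as to create a tear in $\mathbf x(B_{r_i}(z_0))$, with $f$ unchanged. The cost changes by at most $C\e$ in $C^{2,\omega}$ and by at most $C\e\omega_i$ in $C^2$.
\end{lemma}

\begin{proof}
We first construct $\zeta\in C_c^\infty(B_1)$ such that
$$
\zeta_{sstt}\leq1\ \text{ everywhere},\qquad \zeta_{sstt}=1\ \text{ and }\ \Delta\zeta=0\ \text{ near }0.
$$
Choose $\phi,a,b\in C_c^\infty(\R)$ as follows: $\phi=s^2/2$ near $0$ and $|\phi''|\leq1$; $b=1$ near the support of $\phi$; $a=s^4/24$ near $0$ and $\|a''\|_\infty\|b''\|_\infty\leq1/2$. The last condition is met by cutting off $s^4/24$ at a small scale. Let
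$$
\zeta:=\phi(s)\phi(t)-a(s)b(t)-b(s)a(t).
$$
Near $0$ this is the harmonic polynomial $\frac14s^2t^2-\frac1{24}(s^4+t^4)$. The last two terms contribute to $\zeta_{sstt}$ only where the first does not, so $\zeta_{sstt}\leq1$. A rescaling puts the support in $B_1$.

Now choose finitely many $a_j\in[0,\e\omega_j]$, $j\geq i$, with sum $\rho_0$, and set
$$
Z(z):=\sum_ja_jr_j^4\,\zeta\Bigl(\frac{z-z_0}{r_j}\Bigr).
$$
Perform the substitution
\begin{equation}\label{sub}
U\mapsto U+Z_{ss},\qquad V\mapsto V-Z_{tt}.
\end{equation}
In the ball, $-U_{tt}$ and $V_{ss}$ both become $\rho_0-Z_{sstt}$, which is nonnegative and vanishes near $z_0$. The image of the ball under $\mathbf x$ is unchanged, so \eqref{jac} still holds. The function $U-V$ changes by $\Delta Z$. The $j$-th term of $D^2\Delta Z$ is bounded by $Ca_j$, is $Ca_j/r_j$-Lipschitz, and is supported in an annulus $r_j/C\leq|z-z_0|\leq r_j$. These annuli have bounded overlap, and the estimates follow.
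\end{proof}

\subsection{Proof of Theorem \ref{t2}}
\emph{Proof of} (i). Apply Lemma \ref{block} once to $U=V=W_0$, with $\e$ small and any modulus such that $\sum\omega_j=\infty$.

\smallskip
\emph{Proof of} (ii). Let $\{\mathcal B_k\}$ be a countable basis of open subsets of $\Omega$. Starting from $W_0$, we create at step $k$ a tear in $\mathcal B_k$. We keep $\rho:=-U_{tt}=V_{ss}$ smooth, and we change the cost by at most $2^{-k}\delta$ in $C^{2,\omega}$.

Since $\mathbf x_\sharp\rho=1$, there is $z_0$ with $\rho(z_0)>0$ and $\mathbf x(z_0)\in\mathcal B_k$. We first make $\rho$ constant near $z_0$. Integrating $\rho-\rho(z_0)$ twice in $s$ and twice in $t$ from $z_0$ gives a smooth function that is $O(|z-z_0|^5)$. Cut it off at scale $r$, call the result $Z$, and apply \eqref{sub}. We have $\|Z\|_{C^4}=O(r)$ and $\|Z\|_{C^5}=O(1)$. So $\rho$ stays positive near $z_0$, and the cost changes by $O(r/\omega(r))$ in $C^{2,\omega}$. This tends to zero with $r$, because $\omega$ is concave and $\sum\omega_j=\infty$.

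Next apply Lemma \ref{block} with $\e$ small and $i$ large. Both modifications take place in $\{\rho>0\}$, so they do not affect the previous tears. The costs converge in $C^{2,\omega}$, and the plans converge to the optimal plan of the limit cost. That plan has a tear in each $\mathcal B_k$.

\smallskip
\emph{Proof of} (iii). Let $\sum\omega_je^{KS_j}=\infty$. By (ii) we may assume that $\tau_i:=\sum_{j\geq i}\omega_j$ is finite. Since $\sum\omega_i\tau_i^{-1/2}\leq2\tau_0^{1/2}$, we must have
\begin{equation}\label{limsup}
\limsup_{i\to\infty}\tau_i\,e^{2KS_i}=\infty.
\end{equation}
We use the density to make $\rho_0$ so small that Lemma \ref{block} applies.

Work around a point of $\Omega$, which we take as the origin. Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, let $\ell$ be large, and set
$$
b_j:=4K\varpi_{2j},\qquad\lambda_\ell:=1,\qquad\lambda_{j+1}:=(1-b_j)\lambda_j,
$$
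$$
U=V=W:=\Bigl(1-\sum_{j=\ell}^{i-1}b_j\lambda_j\,\chi(z/r_j)\Bigr)W_0 .
$$
Then $W=\lambda_iW_0$ on $B_{r_i}$. On the annulus $r_{j+1}\leq|z|\leq r_j$ we have $W=\lambda_j(1-b_j\chi(z/r_j))W_0$, so $W_{ss}$ and $-W_{tt}$ equal $\lambda_j(1+O(b_j))$ there.

Define $f$ by \eqref{jac}. On the image of the $j$-th annulus, $\|D\mathbf x^{-1}\|\leq C/\lambda_j\leq C/r_j$, and therefore
$$
|f-1|\leq Cb_j=4CK\varpi(r_j^2),\qquad|\nabla f|\leq Cb_j/r_j^2.
$$
Also $f=1$ on the boundary of this image. Hence $f$ has modulus $CK\varpi$, with $C$ independent of $\ell$ and $i$. Since $2\varpi_{2j}\geq\varpi_{2j}+\varpi_{2j+1}$,
$$
\lambda_i\leq\exp\Bigl(-\sum_{j=\ell}^{i-1}b_j\Bigr)\leq e^{2KS_{2\ell}}e^{-2KS_i}.
$$
By \eqref{limsup} we can choose $i$ with $\lambda_i<\tau_i$. Lemma \ref{block} with $\e=1$ then creates a tear in $B_{r_\ell}$.

Finally, fix a compact nowhere dense set of positive area in $\Omega$. Perform this construction in a sequence of disjoint discs, with $\ell\to\infty$, accumulating at every point of this set. The perturbations have disjoint supports and uniformly bounded norms in $C^{2,\omega}$ and $C^{0,\varpi}$, and they tend to zero in $C^2$ and $C^0$. So the limit cost and density have the required regularity, and each disc contains a tear. An open set on which $T$ is continuous must therefore miss the compact set. \qed

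\section{Proof of Theorem \ref{t3}}

We use the following facts from \cite{Mc,CMS}, valid for $C^2$ metrics. The potentials are semiconvex. If $\Phi(x,y)=0$ and $u$ is differentiable at $x$, then $y=\exp_x\nabla u(x)$ and the minimizing geodesic from $x$ to $y$ is unique. In particular, as $f>0$, the potentials are unique up to constants. For a.e.\ $x$, the point $T(x)$ is not in the cut locus of $x$, and \eqref{eq:MA} holds in coordinates.

If $\G\in C^{2,\alpha}$, then $\exp$ is $C^{1,\alpha}$. So, off the cut locus, $c=d^2/2$ is $C^{2,\alpha}$ and $D_{xy}c$ is invertible. The proof of Theorem \ref{t1} is local near a good pair, and (i) follows from Remark \ref{r1}.

We prove (ii) by contradiction. Suppose that the triples whose map is continuous on $B$ are dense in a nonempty open set $\mathcal O\subset\mathcal X$. We first use the density to make the map very eccentric in a small ball. We then corrugate the metric along the geodesics issuing from that ball.

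\smallskip
\noindent\emph{Step 1: an eccentric solution.}
Choose a smooth triple $(\G,f,g)\in\mathcal O$ with $f\not\equiv g$ on $B$. For smooth data, $T$ is a smooth diffeomorphism between open sets of full measure (see \cite{DF}, or \cite{OPR} and Schauder theory). So there is $x_0\in B$ such that $y_0:=T(x_0)\neq x_0$ is not in the cut locus of $x_0$, and $u,v$ are smooth near $x_0,y_0$.

Take normal coordinates at $x_0$ with $\nabla u(0)=\ell e_n$, where $\ell=d(x_0,y_0)$. Take coordinates at $y_0$ with $D_{xy}c(0,0)=-\Id$. Let $H_0:=D^2u(0)+D_{xx}c(0,0)>0$ and $a:=\det H_0$, and set
$$
H:=\diag(a\lambda,\lambda^{-1},1,\dots,1).
$$
Small parameters $\e,\lambda,\varrho,r$ will be chosen in this order. The constants $C$, and those in $O(\cdot)$, do not depend on them. We write $o(1)$ for quantities that become arbitrarily small if $\varrho$ is small and then $r$ is small.

Join $H_0$ to $H_1:=H$ by a smooth path $\{H_\sigma\}_{\sigma\in[0,1]}$ of positive matrices of determinant $a$.

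\emph{Claim.} Let $w-u$ be smooth and supported in $\overline B_{\varrho_1}$, and suppose that $D^2w+D_{xx}c(0,0)$ stays close to this path on $B_{\varrho_1}$. If it is close enough and $\varrho_1$ is small, then $\exp\nabla w$ is the optimal map onto $g$ from a smooth density, which is as close to $f$ in $C^0$ as we wish.

Indeed, there are a ball $\mathcal U\ni x_0$ and a neighborhood $\mathcal V$ of $y_0$, independent of $w$, such that $w+c(\cdot,y)$ is uniformly convex on $\mathcal U$ for $y\in\mathcal V$. The only zero of $\Phi(\cdot,y_0)$ is $x_0$, and the only zero of $\Phi(x_0,\cdot)$ is $y_0$. So, after shrinking $\mathcal V$, the function $\Phi$ has a fixed positive lower bound on $(M\setminus\mathcal U)\times\mathcal V$ and on $B_{\varrho_1}\times(M\setminus\mathcal V)$. Moreover $w\to u$ in $C^1$ as $\varrho_1\to0$. It follows that each differentiability point $x$ is a global minimizer of $w+c(\cdot,\exp_x\nabla w(x))$. By uniform convexity, $\exp\nabla w$ is a diffeomorphism near $\overline B_{\varrho_1}$. It agrees with $T$ outside this ball, so it has the same image of the ball. Its Jacobian is close to that of $T$ because $\det H_\sigma=a$. This proves the claim.

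We apply the claim to
$$
u_1:=u+\tfrac12\bigl(H_{\sigma(x)}-H_0\bigr)x\cdot x,\qquad\sigma(x):=\sigma_0\Bigl(\frac{\log|x|}{\log\varrho_1}\Bigr),
$$
where $\sigma_0:\R\to[0,1]$ is smooth, vanishes on $(-\infty,1]$, and equals $1$ on $[2,\infty)$. This is allowed, since the terms of $D^2u_1$ involving derivatives of $\sigma$ tend to zero with $\varrho_1$. Fix $\varrho_1$ small, depending on $\lambda$, and let $T_1:=\exp\nabla u_1$.

\smallskip
\noindent\emph{Step 2: a phase constant along geodesics.}
Since $n\geq3$, the matrix $D^2u_1(0)=H-D_{xx}c(0,0)$ annihilates $e_n$. Hence, for each $\beta\in[0,1]$, the local solution of
$$
|\nabla\phi|=\ell,\qquad\phi=u_1+\beta|x'|^4\ \text{ on }\{x_n=0\},\qquad\partial_n\phi(0)>0,
$$
has the same $2$-jet at $0$ as $u_1$. Its gradient lines are geodesics, which we prolong and call \emph{leaves}.

For $(x,y)$ near $(x_0,y_0)$, let $q_\tau(x,y)$, $0\leq\tau\leq1$, be the minimizing geodesic. For $\tau\in[\frac14,\frac34]$, let $E\geq0$ be the Hessian at $q_\tau$ of
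$$
q\mapsto \frac{c(x,q)}{\tau}+\frac{c(q,y)}{1-\tau}.
$$
The minimum of this function is $c(x,y)$. Differentiating at $(x_0,y_0)$ gives $E[D_xq_\tau\,\xi,D_yq_\tau\,\zeta]=\xi\cdot\zeta$. So $E$, $D_xq_\tau$, and $D_yq_\tau$ are invertible. Expanding the square, we obtain the infinitesimal form of Mather's shortening lemma (see \cite[Chapter 8]{V}):
\begin{equation}\label{mather}
|\xi|+|\zeta|\leq C\,|D_xq_\tau\,\xi+D_yq_\tau\,\zeta|\qquad\text{if }\xi\cdot\zeta\geq0.
\end{equation}

The map $\exp\nabla\phi$ has differential $H$ at $0$. By \eqref{mather} with $\zeta=H\xi$, the leaves foliate a thin tube $\mathcal N$ around the arc $\{q_\tau(x_0,y_0):\frac14\leq\tau\leq\frac34\}$. On $\mathcal N$ and near $x_0$, let $\Theta\in\R^{n-1}$ denote the initial point of the leaf on $\{x_n=0\}$. Set
$$
\vartheta:=k\cdot\Theta,\qquad\text{where }\ |k-(1,\lambda^{-1},0,\dots,0)|\leq\e.
$$
At $x_0$ we have $d\vartheta(\xi)=k\cdot\xi'$, so $|d\vartheta(\xi)|\leq2(|\xi|+|H\xi|)$. Since $\vartheta$ is constant on leaves, \eqref{mather} gives, for a thin enough tube,
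\begin{equation}\label{grad}
|\nabla\vartheta|\leq C\quad\text{in }\mathcal N.
\end{equation}
The point is that $C$ does not depend on $\lambda$.

We can choose $\beta$ and $k$ with the following property.
\begin{enumerate}
\item[$(*)$] For a.e.\ $x$ with $T_1(x)\neq x$, the geodesic $q$ from $x$ to $T_1(x)$ satisfies $\frac d{d\tau}\vartheta(q(\tau))\neq0$ for a.e.\ $\tau$ such that $q(\tau)\in\mathcal N$.
\end{enumerate}
Indeed, the foliations for different $\beta$ share only the central leaf. So the sets of pairs $(x,\tau)$ at which $q$ is tangent to a leaf are disjoint up to null sets, and all but countably many of them are null. For such a $\beta$, property $(*)$ holds for a.e.\ $k$ by Fubini's theorem.

Using a cutoff at scale $\varrho$, construct $u_2$ equal to $\phi$ on $B_\varrho$ and to $u_1$ outside $B_{2\varrho}$, with $\|u_2-u_1\|_{C^2}=o(1)$. By the claim, $T_2:=\exp\nabla u_2$ is optimal for a triple $(\G,f_2,g)$ with $f_2$ close to $f$. Let $\gamma_2$ be its plan, and let $\Phi_2$ be the corresponding function $\Phi$.

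\smallskip
\noindent\emph{Step 3: corrugating the metric.}
Take $\chi\in C_c^\infty(\mathcal N)$, with $0\leq\chi\leq1$ and $\chi=1$ near the central arc. Set
$$
\G_r:=\bigl(1+\e r^2\chi\cos(\vartheta/r)\bigr)\G.
$$
By \eqref{grad}, $\|\G_r-\G\|_{C^2}\leq C\e$ for small $r$. So $(\G_r,f_2,g)\in\mathcal O$ if $\e$ is small, independently of $\lambda$. By assumption there is a triple within distance $r^3$ of this one whose optimal map $\mathcal T_r$ is continuous on $B$. Let $\gamma_r$ be its plan and $c+e_r$ its cost. As $r\to0$, we have $\gamma_r\to\gamma_2$ weakly. The normalized potentials converge uniformly, so $\mathcal T_r\to T_2$ uniformly on $B_\varrho$.

Up to an error $O(r^3)$, the value $e_r(x,y)$ lies between the two values of
\begin{equation}\label{osc}
\frac{\e r^2}2\int_0^1\chi(q)\cos(\vartheta(q)/r)\,|\dot q|^2\,d\tau
\end{equation}
obtained by taking for $q$ a minimizing geodesic of $\G_r$ and one of $\G$. The Christoffel symbols of these metrics differ by $O(\e r)$. We deduce three properties.
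\begin{enumerate}
\item[(a)] $|e_r|\leq C\e r^2$.
\item[(b)] For a.e.\ $x\notin B_{2\varrho}$, we have $r^{-2}e_r(x_r,y_r)\to0$ whenever $r\to0$ and $(x_r,y_r)\to(x,T_2(x))$.
\item[(c)] If $\hat x\in B_\varrho$ and $(x,y)$ is within distance $\nu r$ of $(\hat x,T_2(\hat x))$, then
$$
e_r(x,y)=\e r^2\bigl(A\cos(\vartheta(\hat x)/r)+O(\nu+\e)+o(1)\bigr),
$$
where $A:=\frac{\ell^2}2\int_0^1\chi(q_\tau(x_0,y_0))\,d\tau\geq\ell^2/4$.
\end{enumerate}
Property (a) is clear. In (b), the curves in \eqref{osc} converge in $C^2$ to the geodesic from $x$ to $T_2(x)=T_1(x)$. If this geodesic is constant, the factor $|\dot q|^2$ tends to zero. Otherwise we use $(*)$ and integrate by parts where the phase is not stationary. In (c), Gronwall's lemma and the absence of conjugate points show that both curves stay within $C(\nu+\e)r$ of the leaf through $\hat x$. On this leaf $\vartheta$ is constant, and we apply \eqref{grad}.

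\smallskip
\noindent\emph{Step 4: the new map stays close to $T_2$.}
A change of size $r^3$ in the densities changes the optimal cost by $O(r^3)$. So the optimality of $\gamma_r$ gives
$$
\int\Phi_2\,d\gamma_r\leq\int e_r\,d(\gamma_2-\gamma_r)+O(r^3).
$$
By (a), (b), and Fatou's lemma for weakly converging measures, the right hand side is at most $C\e r^2|B_\varrho|$ for small $r$. On $B_\varrho$ we have $DT_2=H+o(1)$, and $D_{yy}\Phi_2=H^{-1}+o(1)$ along the graph of $T_2$. Hence
$$
\int_{B_\varrho}\bigl|H^{-1/2}(\mathcal T_r-T_2)\bigr|^2\leq C\e r^2|B_\varrho|.
$$
Given $\bar x\in B_{\varrho/2}$, let $\mathcal T$ denote $\mathcal T_r$ in the coordinates
$$
\bigl(\bar x+rH^{-1/2}x,\ T_2(\bar x)+rH^{1/2}y\bigr).
$$
By averaging over $\bar x$, we can choose it so that $\int_{B_1}|\mathcal T(x)-x|^2\,dx\leq C\e$.

Let $x,x'\in B_1$, $y=\mathcal T(x)$, and $y'=\mathcal T(x')$. Exchanging the two targets cannot lower the cost. Writing $e_r$ in the same coordinates, this reads
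\begin{multline}\label{mono}
(x-x')\cdot(y-y')+o(1)|x-x'||y-y'|\\
\geq r^{-2}\bigl(e_r(x,y)+e_r(x',y')-e_r(x,y')-e_r(x',y)\bigr).
\end{multline}
Set $\nu:=\e^{1/(n+2)}$. For $x\in\overline B_{1/2}$ with $\xi:=\mathcal T(x)-x\neq0$, Chebyshev's inequality gives $x'\in B_\nu(x+2\nu\xi/|\xi|)$ with $|\mathcal T(x')-x'|\leq C\nu$. For this choice the left hand side of \eqref{mono} is at most $-\frac12\nu|\xi|+C\nu^2$, while the right hand side is at least $-C\e$. Therefore
\begin{equation}\label{sup}
|\mathcal T(x)-x|\leq C\nu\qquad\text{in }\overline B_{1/2}.
\end{equation}

\smallskip
\noindent\emph{Step 5: conclusion.}
Consider the map that sends $x$ to $(x_1,y_2,x_3,\dots,x_n)$, where $y=\mathcal T(x)$. It is continuous, and it is close to the identity on $\overline B_{1/2}$ by \eqref{sup}. By Brouwer's theorem its image contains $B_{1/4}$. So, for $\lambda$ small and $|s|,|t|\leq2\pi$, the graph of $\mathcal T$ contains a point with
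$$
x_1=\sqrt{a\lambda}\,s,\qquad y_2=\sqrt\lambda\,t,\qquad x_3=\dots=x_n=0.
$$
Its other coordinates satisfy $|x_2|,|y_1|\leq1$ and $|y_3|,\dots,|y_n|\leq C\nu$. In the original coordinates, any pair with these properties is within distance $C(\nu+\sqrt\lambda)r$ of $(\hat x,T_2(\hat x))$, where $\hat x:=\bar x+r(s,\lambda t,0,\dots,0)$. By (c) and the choice of $k$, such a pair satisfies
$$
r^{-2}e_r(x,y)=\e\Bigl(A\cos\bigl(\vartheta(\bar x)/r+s+t\bigr)+O(\nu+\sqrt\lambda)+o(1)\Bigr).
$$
Choose $s\in[-\pi,\pi]$ with $\vartheta(\bar x)/r+s\in2\pi\mathbb Z$. Let $(x,y)$ and $(x',y')$ be points of the graph with parameters $(s,0)$ and $(s+\pi,\pi)$. The cosine equals $1$ at both. The exchanged pairs $(x,y')$ and $(x',y)$ have parameters $(s,\pi)$ and $(s+\pi,0)$, and there it equals $-1$. On the other hand, $(x-x')\cdot(y-y')\leq C\sqrt\lambda$. So \eqref{mono} gives
$$
C\sqrt\lambda+o(1)\geq\e\bigl(\ell^2-C\nu-C\sqrt\lambda\bigr).
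$$
This is false if $\e$ is small, $\lambda\ll\e^2$, and then $\varrho$ and $r$ are small.

This proves the first assertion of (ii). The second follows by letting $B$ run over a countable basis of open sets. \qed

\end{document}
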